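\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\be}{\mathbf E}
\newcommand{\bp}{\mathbf P}
\newcommand{\cac}{\mathcal C}
\newcommand{\der}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\vp}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The critical H\"older exponent for fractional equations]{Fractional differential equations with H\"older nonlinearities: the critical exponent}
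\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $dy_t=\si(y_t)\,dB_t$, where $B$ is a multidimensional fractional Brownian motion with Hurst parameter $H\in(1/2,1)$ and $\si$ is an arbitrary $\ka$-H\"older function. Young integration provides solutions when $\ka>1/H-1$. We prove that solutions exist whenever $\ka>1-H$, with no ellipticity or structural assumption, the integral being defined by regularization. This range is optimal: for $\ka=1-H$ we construct a coefficient for which, almost surely, there is no solution on any time interval. For power type coefficients we also solve the equation driven by an arbitrary $\ga$-H\"older signal, in the Riemann--Stieltjes sense, when $\ga+\ka\ge1$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a horizon $T>0$, an $\R^d$-valued signal $x$ which is H\"older continuous of order $\ga>1/2$, and a coefficient $\si:\R^m\to\R^{m\times d}$. This article deals with the equation
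\begin{equation}\label{eq:main}
y_t=a+\int_0^t\si(y_r)\,dx_r,\qquad t\in[0,T].
\end{equation}
If $\si$ is $\ka$-H\"older and $\ga(1+\ka)>1$, the integral is a Young integral and solutions exist \cite{Ly,Da}. An example of Davie \cite{Da} shows that this condition cannot be relaxed for general signals and coefficients.

Le\'on, Nualart and Tindel \cite{LNT} asked whether \eqref{eq:main} can nevertheless be defined and solved when $\si$ is merely H\"older continuous. They treated coefficients behaving like $|\xi|^\ka$. Their multidimensional theorem gives a solution, absorbed at the origin, under the condition $\ga+\ka>1$. It requires $\si$ to be radial, bounded below by a multiple of $|\xi|^\ka$ and differentiable off the origin, and it requires $x$ to be H\"older rough.

Later progress has also relied on special structure. Chakraborty and Tindel \cite{CT} carried the power type theory over to rough paths. Discontinuous coefficients are handled by a Lamperti transform in dimension one \cite{TV}, and by a Doss transform when $\si^{-1}$ has curl-free columns \cite{HTV}. For a fractional Brownian motion $x=B$ with Hurst parameter $H>1/2$, Matsuda and Perkowski \cite{MP} integrate irregular functions of $B$ itself. Matsuda and Mayorcas \cite{MM}, improving on \cite{MP}, prove pathwise uniqueness for elliptic $\si$ with $\ka>1/(2H)$. For a general H\"older coefficient, however, the best existence condition we know of is still Young's, namely $\ka>1/H-1$; see \cite[Section 1.1]{MM}.

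Here is why a better condition can be expected. Once mollified at scale $\ep$, the coefficient has a gradient of size $\ep^{\ka-1}$. Suppose that integrals against $B$ over a time $\ell$ could be bounded by $\ell^H$ times the supremum of the integrand. Then the mollified flow would distort distances very little until the time $\ell=\ep^{(1-\ka)/H}$. Halving $\ep$ would displace the solution by at most $\ep$ during each such period, hence by $\ep/\ell$ per unit time. These displacements are summable over dyadic scales exactly when $H+\ka>1$. Our results confirm this picture, and are as follows.

\smallskip\noindent\textbf{(1)}
For power type coefficients we remove the radial symmetry, the lower bound and the roughness assumed in \cite{LNT}, and we include the case $\ga+\ka=1$. The integral is a true Riemann--Stieltjes integral (Theorem \ref{thm:power}).

\smallskip\noindent\textbf{(2)}
Our main result is Theorem \ref{thm:exist}. Let $x=B$ and let $\si$ be \emph{any} $\ka$-H\"older function with
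\[
\ka>1-H .
\]
Then almost surely \eqref{eq:main} has a solution for every initial condition, which is H\"older continuous of every order less than $H$. The integral is that of Russo and Vallois \cite{RV}, and it is also a limit of Riemann sums along suitable partitions.

\smallskip\noindent\textbf{(3)}
This range cannot be enlarged, even by its endpoint. For $d\ge2$ and $m\ge6$ there is a deterministic, compactly supported, $(1-H)$-H\"older coefficient for which \eqref{eq:main} almost surely has no solution on any interval (Theorem \ref{thm:nonexist}).

\smallskip
Thus the fractional equation is solvable for all $\ka$-H\"older coefficients in all dimensions if and only if $\ka>1-H$. Uniqueness fails in general, as already observed in \cite{LNT}. We do not determine the threshold for elliptic coefficients or for small $m$. Nor do we prove, in (2), that Riemann sums converge along every prescribed sequence of partitions.

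The proof of (2) adapts the forward--backward martingale decomposition of Lyons and Zheng \cite{LZ}, used as the ``It\^o trick'' in \cite{GJ}. It becomes available once $B$ is approximated by superpositions of Ornstein--Uhlenbeck processes, an idea for which we refer to \cite{CC}. The passage from one scale to the next is a telescoping argument of the kind found in \cite{Da}. The example in (3) rests on the winding of a planar path among punctures, in the spirit of \cite{LM}, and on Kesten's theorem \cite{Ke}.

Section \ref{sec:int} introduces the integral, and Section \ref{sec:power} treats power type coefficients. The existence theorem is proved in Section \ref{sec:exist} and the counterexample is built in Section \ref{sec:counter}.

\smallskip\noindent\textbf{Notations.}
We set $\der f_{st}=f_t-f_s$, and $\|f\|_{\ga;I}$ is the $\ga$-H\"older seminorm on $I$; the interval is omitted when it is clear. The constants $c,C>0$ may change from line to line, and $\lesssim$ denotes an inequality up to such a constant. Signals are defined on all of $\R$. We write $B$ for a two-sided $d$-dimensional fractional Brownian motion with $H\in(1/2,1)$.

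\section{Integration beyond Young's condition}\label{sec:int}

\subsection{Elements of Young integration}
The following facts are standard; see \cite{FV}. Let $1/2<\ga<\ga'<1$. If $f,x\in\cac^\ga$ and $r\in[s,t]$, then
\begin{equation}\label{eq:young}
\Big|\int_s^tf\,dx-f_r\,\der x_{st}\Big|\le C\|f\|_{\ga;[s,t]}\|x\|_{\ga;[s,t]}|t-s|^{2\ga}.
\end{equation}
Let $y\in\cac^\ga(I)$ solve $dy=V(y)\,dx$, where $V$ is $L$-Lipschitz on $y(I)$. It follows from \eqref{eq:young} that, for some $c_*>0$ and all $r\in I$,
\begin{equation}\label{eq:apriori}
L\|x\|_{\ga;I}|I|^\ga\le c_*\quad\Longrightarrow\quad\|y\|_{\ga;I}\le2|V(y_r)|\,\|x\|_{\ga;I}.
\end{equation}
We also use the elementary bound
\begin{equation}\label{eq:shift}
\|x_{\cdot+u}-x_{\cdot+u'}\|_\ga\le2\|x\|_{\ga'}|u-u'|^{\ga'-\ga},
\end{equation}
and the fact that a continuous function whose increments over dyadic intervals $I$ are at most $A|I|^\ga$ has $\ga$-H\"older seminorm at most $CA$.

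We call $V$ \emph{regular} if it is smooth and its derivatives of order at least one are bounded. In this case $dy=V(y)\,dx$ generates a flow of smooth diffeomorphisms $\Phi_{st}$. Its derivatives solve the differentiated equations, and the solution depends continuously on $x$ in $\cac^\ga$.

\subsection{The integral via regularization}
For continuous $f$ and $h\ne0$ we set
\[
I^h_t(f)=\int_0^tf_r\,\frac{x_{r+h}-x_r}{h}\,dr .
\]
When $f\in\cac^\ga$ and $x\in\cac^{\ga'}$ we have
\begin{equation}\label{eq:average}
I^h_t(f)=\frac1h\int_0^h\Big(\int_0^tf_r\,dx_{r+u}\Big)du .
\end{equation}
By \eqref{eq:young} and \eqref{eq:shift}, $I^h(f)$ then converges uniformly to the Young integral as $h\to0$. The same argument works for any two H\"older exponents whose sum exceeds one. The next definition, which uses the forward integral of \cite{RV}, therefore extends Young's notion of solution.

\begin{definition}\label{def:sol}
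A continuous path $y$ is a \emph{solution} of \eqref{eq:main} on $[0,T]$ if
\[
y_t=a+\lim_{h\downarrow0}I^h_t(\si(y))\qquad\text{for every }t\in[0,T].
\]
It is a \emph{uniform solution} if the convergence is uniform in $t$ and holds as $h\to0$ with either sign.
\end{definition}

For a uniform solution the forward, backward and symmetric integrals of \cite{RV} all exist and agree.

\subsection{Link with Riemann sums}
The multidimensional solutions of \cite{LNT} are limits of Riemann sums along well chosen partitions. In our setting almost any random choice will do.

\begin{proposition}\label{prop:riemann}
Let $x,y\in\cac^\ga$ with $\ga>1/2$, and let $y$ be a uniform solution. Let $t^n_1<t^n_2<\cdots$ be the points of a Poisson process of intensity $2^n$ on $\R_+$. Then almost surely, uniformly in $t\in[0,T]$,
\[
y_t=a+\lim_{n\to\infty}\sum_{t^n_{i+1}\le t}\si(y_{t^n_i})\,\der x_{t^n_it^n_{i+1}}.
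\]
\end{proposition}

\begin{proof}
Set $\nu=2^n$ and $b=\nu^{\ep-1}$, with $\ep>0$ small. Let $R_{st}=\der y_{st}-\si(y_s)\der x_{st}$ if $t\le T\wedge(s+b)$, and $R_{st}=0$ otherwise. Thus $|R_{st}|\lesssim b^\ga$. By the Borel--Cantelli lemma, for large $n$ all gaps meeting $[0,T]$ are shorter than $b$, and each cell $[jb,(j+1)b)$ meeting $[0,T]$ holds at most $2\nu^\ep$ points. Let $X_j$ be the sum of the $R_{t^n_it^n_{i+1}}$ with $t^n_i$ in the $j$th cell. Since $\nu^\ep b^\ga\to0$, it suffices to show that $\sum_{j<k}X_j\to0$ uniformly over $kb\le T-b$.

The variable $X_j$ depends only on the cells $j$ and $j+1$, and $\be|X_j|^2\lesssim\nu^{2\ep}b^{2\ga}$. The maximal inequality, applied separately to even and odd indices, gives
\[
\be\max_k\Big|\sum_{j<k}(X_j-\be X_j)\Big|^2\lesssim\nu^{2\ep}b^{2\ga-1},
\]
which is summable in $n$ for small $\ep$. Moreover
\[
\sum_{j<k}\be X_j=\int_0^b\nu^2he^{-\nu h}\Big(\frac1h\int_0^{kb}R_{r,r+h}\,dr\Big)dh .
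\]
The weight $\nu^2he^{-\nu h}$ is a probability density. The expression in parentheses equals $\der y_{0,kb}-I^h_{kb}(\si(y))+O(h^\ga)$, which tends to zero uniformly.
\end{proof}

\section{Power type coefficients}\label{sec:power}

In this section $x\in\cac^\ga$ is an arbitrary signal, with $\ga>1/2$.

\begin{hypothesis}\label{hyp:power}
For some $\ka\in(0,1)$ we have $|\si(\xi)|\lesssim|\xi|^\ka$ on $\R^m$, and
\[
|\si(\xi)-\si(\xi')|\lesssim(|\xi|\wedge|\xi'|)^{\ka-1}|\xi-\xi'|\qquad\text{for }\xi,\xi'\ne0 .
\]
\end{hypothesis}

This is implied by \cite[Hypothesis 2.1]{LNT}. We say that a continuous path $y$ \emph{solves the equation off the origin} if it is a $\ga$-H\"older Young solution on each compact interval on which it does not vanish. The next lemma is a form of the regularity gain of \cite{LNT} which needs no stopping times.

\begin{lemma}\label{lem:gain}
Assume Hypothesis \ref{hyp:power} and let $y$ solve the equation off the origin. Let $I=[s,t]$, $h=t-s$, $M=\max_I|y|>0$ and $R_I=\max_{r\in I}|\der y_{st}-\si(y_r)\der x_{st}|$. Then
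\[
|\der y_{st}|\lesssim M^\ka h^\ga,\qquad R_I\lesssim M^\ka h^\ga\wedge M^{2\ka-1}h^{2\ga}.
\]
If $y$ vanishes somewhere in $I$, then $M\lesssim h^{\ga/(1-\ka)}$.
\end{lemma}

\begin{proof}
Suppose first that $h^\ga\le cM^{1-\ka}$, with $c$ small. Take a point where $|y|=M$, and let $J\subset I$ be the largest interval around it on which $|y|\ge M/2$. On $y(J)$ the Lipschitz constant of $\si$ is $O(M^{\ka-1})$, so \eqref{eq:apriori} gives $\|y\|_{\ga;J}\lesssim M^\ka$. The oscillation of $y$ on $J$ is thus less than $M/2$. Hence $J=I$, the path does not vanish, and the bounds follow from \eqref{eq:young}.

In the opposite case $M\lesssim M^\ka h^\ga\lesssim M^{2\ka-1}h^{2\ga}$, and all the claims follow from $|\der y_{st}|\le2M$ and $|\si(y_r)|\lesssim M^\ka$.
\end{proof}

\begin{theorem}\label{thm:power}
Assume Hypothesis \ref{hyp:power}.

\noindent\emph{(i)} For every $a$ there is a path starting at $a$ which solves the equation off the origin. Every such path belongs to $\cac^\ga([0,T])$.

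\noindent\emph{(ii)} If $\ga+\ka\ge1$, every such path satisfies \eqref{eq:main} on $[0,T]$, and the integral is the limit of the Riemann sums along arbitrary tagged partitions with vanishing mesh.
\end{theorem}

\begin{proof}
Lemma \ref{lem:gain} gives $\|y\|_\infty\le|a|+C\|y\|_\infty^\ka$. This bounds $\|y\|_\infty$, and then $\|y\|_\ga$. For $a=0$ we may take $y=0$. For $a\ne0$, local existence \cite[Section 2]{Da} lets us continue a solution as long as it stays in a compact subset of $\R^m\setminus\{0\}$. By the H\"older bound it either reaches time $T$ or converges to $0$, in which case we extend it by $0$. This proves (i).

For (ii), Lemma \ref{lem:gain} yields $R_I\lesssim h^{\ga/(1-\ka)}$ if $\ka\le1/2$, and $R_I\lesssim h^{2\ga}$ otherwise. Hence $R_I/|I|$ is bounded. Let $I$ shrink to a point $r\in I$. If $y_r\ne0$, then $R_I=O(h^{2\ga})=o(h)$. If $r$ is a density point of $\{y=0\}$, every point of $I$ is within $o(h)$ of a zero of $y$. Then $M=o(h^{\ga/(1-\ka)})$, and again $R_I\lesssim M^\ka h^\ga=o(h)$. These two cases cover almost every $r$. By dominated convergence, $\sum_IR_I\to0$ along any sequence of partitions with vanishing mesh.
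\end{proof}

\section{Equations driven by fractional Brownian motion}\label{sec:exist}

\subsection{Setting}
From now on $x=B$. The only assumption in this section is the following.

\begin{hypothesis}\label{hyp:holder}
There is $\ka\in(1-H,1)$ such that $|\si(\xi)-\si(\xi')|\lesssim|\xi-\xi'|^\ka$ for all $\xi,\xi'\in\R^m$.
\end{hypothesis}

Given a regular $V:\R^m\to\R^{m\times d}$ with columns $V^j$ and flow $\Phi$, we set
\[
\Psi^u_{st}(\xi)=\int_s^tV(\Phi_{sr}\xi)\,dB_{r+u},\qquad u\in\R .
\]
In particular $\Phi_{st}\xi=\xi+\Psi^0_{st}(\xi)$. The shift $u$ will give access to $I^h$ through \eqref{eq:average}.

\subsection{A forward--backward estimate}
The point of the next result is that its constants involve no derivative of $g$, and no derivative of $V$ other than its divergence.

\begin{proposition}\label{prop:fb}
Let $V$ and $g:\R^m\to\R^d$ be regular, with $|\operatorname{div}V^j|\le1$ and $|g^j|\le1$ for all $j$. Let $K,K'\subset\R^m$ be open balls. Then for $0\le s<t\le1$, $u\in\R$ and $\la>0$,
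\[
\int_K\bp\Big(\Phi_{01}\xi\in K',\ \Big|\int_s^tg(\Phi_{0r}\xi)\cdot dB_{r+u}\Big|>\la(t-s)^H\Big)\,d\xi\le C(|K|+|K'|)e^{-c\la^2},
\]
where $c$ and $C$ depend only on $H$ and $d$.
\end{proposition}

\begin{proof}
We say that a random variable $A$ has \emph{size} $b$ if $\bp(|A|>\la b)\le Ce^{-c\la^2}$ for all $\la>0$, with constants depending only on $H$ and $d$. Set $h=t-s$.

\smallskip\noindent\emph{Step 1: Approximation of the noise.}
We have $H(2H-1)|r|^{2H-2}=\int_0^\infty e^{-\theta|r|}\mu(d\theta)$, where $\mu(d\theta)=c_H\theta^{1-2H}d\theta$. For $N\ge1$ and $1\le i\le N^2$, let $\theta_i=i/N$ and $c_i^2=\mu((\theta_i-1/N,\theta_i])$. Then
\begin{equation}\label{eq:modes}
\sum_{\theta_i\le L}c_i^2\lesssim L^{2-2H},\qquad\sum_{\theta_i>L}\frac{c_i^2}{\theta_i}\lesssim L^{1-2H},\qquad L>0 .
\end{equation}
The second bound follows from the first by a dyadic decomposition, because $H>1/2$.

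Let $v^i$ be independent stationary Ornstein--Uhlenbeck processes in $\R^d$, with
\[
dv^i=-\theta_iv^i\,dr+\sqrt{2\theta_i}\,dW^i,
\]
and set $X_t=\sum_ic_i\int_0^tv^i_r\,dr$. The covariance function $\sum_ic_i^2e^{-\theta_i|r|}$ is bounded by $H(2H-1)|r|^{2H-2}$ and converges to it as $N\to\infty$. Hence $X\to B$ in law in $\cac^\ga$ on compact intervals, for $\ga<H$. The event in the statement is an open condition on the signal. By the portmanteau theorem and Fatou's lemma, it suffices to prove the estimate with $X$ in place of $B$, uniformly in $N$. In the rest of the proof $\Phi$ is driven by $X$.

\smallskip\noindent\emph{Step 2: Decomposition of the integral.}
We claim that
\begin{equation}\label{eq:fb}
\int_s^tg(\Phi_{0r}\xi)\cdot dX_{r+u}=A^+(\xi)+A^-(\Phi_{01}\xi),
\end{equation}
where $A^+(\xi)$ and $A^-(\zeta)$ have size $h^H$ for all deterministic $\xi,\zeta$.

Write $G_r=g(\Phi_{0r}\xi)$, which is a $\cac^1$ path. The modes with $\theta_i\le1/h$ contribute at most
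\[
\sqrt d\int_s^t\Big|\sum_{\theta_i\le1/h}c_iv^i_{r+u}\Big|\,dr .
\]
This has size $h^H$ by \eqref{eq:modes} and Jensen's inequality. We include these modes in $A^+$.

Consider now one mode with $\theta>1/h$, and drop the index $i$. By reversibility, $\hat v_r=v_{-r}$ solves the same equation as $v$, with another Brownian motion $\hat W$. Integrate $G_r$ against the equation for $v$, integrate $G_{-r}$ against the equation for $\hat v$, and add. The integrals against $dv$ and $d\hat v$ cancel, and we obtain the pathwise identity
\[
\int_s^tG_r\cdot v_r\,dr=\frac1{\sqrt{2\theta}}\Big(\int_s^tG_r\cdot dW_r+\int_{-t}^{-s}G_{-r}\cdot d\hat W_r\Big).
\]
For $u\ge0$, the variation of constants formula gives
\[
\int_s^tG_r\cdot v_{r+u}\,dr=e^{-\theta u}\int_s^tG_r\cdot v_r\,dr+\int_s^{t+u}\tilde G_q\cdot dW_q,
\]
where
\[
\tilde G_q=\sqrt{2\theta}\int_{[s,t]\cap[q-u,q]}e^{-\theta(r+u-q)}G_r\,dr .
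\]
The process $\tilde G$ depends only on the past of $G$, and $\int|\tilde G_q|^2dq\le2dh/\theta$ by the convolution inequality. For $u<0$ we use the same formula with $\hat v$, $\hat W$ and $G_{-r}$.

We multiply by $c_i$ and sum over the modes. The integrals against the $W^i$ go into $A^+(\xi)$. For fixed $\xi$ they are It\^o integrals in the filtration of $(v^i)_i$. In the integrals against the $\hat W^i$ we substitute $G_r=g(\Phi_{r1}^{-1}\zeta)$, with $\zeta=\Phi_{01}\xi$, and this defines $A^-(\zeta)$. For fixed $\zeta$, the point $\Phi_{r1}^{-1}\zeta$ depends only on the noise on $[r,1]$. These are therefore It\^o integrals in the filtration of $(\hat v^i)_i$. By \eqref{eq:modes}, both martingales have bracket at most $Ch\sum_{\theta_i>1/h}c_i^2/\theta_i\lesssim h^{2H}$. This proves \eqref{eq:fb}.

\smallskip\noindent\emph{Step 3: Change of variables.}
Liouville's formula and \eqref{eq:fb}, applied to $g^j=\operatorname{div}V^j$, give
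\[
\log\det\nabla\Phi_{01}(\xi)=D^+(\xi)+D^-(\Phi_{01}\xi),
\]
where $D^+(\xi)$ and $D^-(\zeta)$ have size $1$. The set of $\xi\in K$ for which $|A^+(\xi)|>\la h^H/2$ or $|D^+(\xi)|>\la$ has expected volume at most $C|K|e^{-c\la^2}$. Every other $\xi$ satisfying the event in the statement has $|A^-(\Phi_{01}\xi)|>\la h^H/2$. By the substitution $\zeta=\Phi_{01}\xi$, the volume of these points is at most
\[
e^{\la}\int_{K'}e^{-D^-(\zeta)}\,\mathbf 1_{\{|A^-(\zeta)|>\la h^H/2\}}\,d\zeta .
\]
The Cauchy--Schwarz inequality bounds the expectation of this quantity by $C|K'|e^{-c\la^2}$.
\end{proof}

\subsection{Regularity estimates for the flow}
We now pass from typical initial conditions to all of them. The higher derivatives of $V$ cost only a polynomial factor in front of a Gaussian tail.

\begin{proposition}\label{prop:flow}
There are constants $c,C,\la_0$, depending only on $H,d,m$, with the following property. Let $M\ge\la\ge\la_0$, and let $V$ be regular with
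\[
\|\nabla V\|_\infty\le\la^{-2},\qquad|V(0)|+\|\nabla^2V\|_\infty+\|\nabla^3V\|_\infty\le M .
\]
Then, outside an event of probability at most $M^Ce^{-c\la^2}$, we have $|\nabla\Psi^u_{0t}(\xi)|\le C/\la$ for all $t\in[0,1]$, $|u|\le M$ and $|\xi|\le M$.
\end{proposition}

\begin{proof}
Fix $1/2<\ga<\ga'<H$. We absorb constants into powers of $M$ by taking $\la_0$ large. Let $\Omega_0$ be the event that $\|B\|_{\ga';[k,k+3]}\le\la$ for all integers $|k|\le M+3$. Fernique's theorem gives $\bp(\Omega_0^c)\le CMe^{-c\la^2}$. On $\Omega_0$, relation \eqref{eq:apriori} yields $\|\Phi_{0\cdot}\xi\|_{\ga;[0,1]}\le M^3$ for $|\xi|\le2M$. Introduce the matrix-valued paths
\[
\mathcal A^u_t(\xi)=\sum_j\int_0^t\nabla V^j(\Phi_{0r}\xi)\,dB^j_{r+u},\qquad Y_t(\xi)=\nabla\Phi_{0t}(\xi),\qquad t\in[0,1].
\]
They satisfy $dY=d\mathcal A^0\,Y$ and $\nabla\Psi^u_{0t}=\int_0^td\mathcal A^u\,Y$.

Let $U\ni0$ be a grid in $[-M,M]$ of mesh $M^{-7/(\ga'-\ga)}$, and set $Q(\xi)=\max_{u\in U}\|\mathcal A^u(\xi)\|_\ga$. On $\Omega_0$ and for $|\xi|\le2M$ we have the following three facts.
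\begin{enumerate}
\item[(a)] By \eqref{eq:young} and \eqref{eq:shift}, $\|\mathcal A^u(\xi)\|_\ga\le Q(\xi)+1/M$ for all $|u|\le M$.
\item[(b)] If $Q(\xi)<3/\la$, then $\|Y(\xi)\|_\infty+\|Y(\xi)\|_\ga\le C$, by \eqref{eq:apriori} applied to the linear equation.
\item[(c)] If $Q(\xi)<3/\la$, then $\nabla_\xi\mathcal A^u=\int\nabla^2V(\Phi)Y\,dB_{\cdot+u}$ has $\ga$-H\"older seminorm at most $M^6$, by (b) and \eqref{eq:young}.
\end{enumerate}
Since $Q$ is continuous, (c) shows that $Q\wedge(2/\la)$ is $M^6$-Lipschitz on the ball $K=\{|\xi|<2M\}$.

If $Q(\xi)>1/\la$, then for some $u\in U$ and some dyadic interval of length $2^{-l}$, an entry of $\la^2\mathcal A^u(\xi)$ has an increment larger than $c\la2^{-l\ga}$. We apply Proposition \ref{prop:fb} to the entries of $\la^2\nabla V$, with $K'=\{|\zeta|<M^4\}$, and get
\[
\int_K\bp\big(\Omega_0,\ Q(\xi)>1/\la\big)\,d\xi\le M^C\sum_{l\ge0}2^l\exp\big(-c\la^24^{l(H-\ga)}\big)\le M^Ce^{-c\la^2}.
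\]
If $\Omega_0$ occurs and $Q(\xi_0)>2/\la$ for one point $|\xi_0|\le M$, then $Q>1/\la$ on the open ball of radius $M^{-7}$ around $\xi_0$. By Markov's inequality this has probability at most $M^{C+7m}e^{-c\la^2}$. On the rest of $\Omega_0$, the claim follows from (a), (b) and \eqref{eq:young}.
\end{proof}

\subsection{Comparison of scales}
Hypothesis \ref{hyp:holder} allows us to fix $\beta$ with $1<\beta<H/(1-\ka)$. We set
\[
\ell_n=2^{-n},\qquad\ep_n=2^{-\beta n},\qquad R_n=2^{n/(1-\ka)}.
\]
Let $\si_n$ be a standard mollification of $\si$ at scale $\ep_n$, and let $\Phi^n$, $\Psi^{n,u}$ correspond to $V=\si_n$. We have
\[
\|\si_n-\si\|_\infty\lesssim\ep_n^\ka,\qquad\|\nabla^k\si_n\|_\infty\lesssim\ep_n^{\ka-k}\quad(k\ge1).
\]
Fix $\ga$ with $\frac12\vee\beta(1-\ka)<\ga<H$. Then $\ep_n^{\ka-1}\ell_n^\ga\to0$. So \eqref{eq:apriori} gives, for large $n$ and with a random constant,
\begin{equation}\label{eq:coarse}
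|\Phi^n_{st}\xi-\xi|\le C(1+|\xi|)^\ka|t-s|^\ga,\qquad0\le s\le t\le T,\quad t-s\le\ell_n .
\end{equation}

\begin{lemma}\label{lem:scales}
Assume Hypothesis \ref{hyp:holder}. There is a constant $\Lambda$ such that, almost surely, for all large $n$,
\begin{equation}\label{eq:compare}
|\Psi^{N,u}_{st}(\xi)-\Psi^{n,u}_{st}(\xi)|\le\Lambda\ep_n
\end{equation}
whenever $N\ge n$, $s\in\ell_n\N$, $s\le t\le(s+\ell_n)\wedge T$, $|u|\le1$ and $|\xi|\le R_n$.
\end{lemma}

\begin{proof}
Choose $\eta>0$ with $(2+\eta)2^{-\beta}<1$. Then choose $\Lambda$ with $(2+\eta)(\Lambda2^{-\beta}+1)\le\Lambda$.

\smallskip\noindent\emph{Step 1: Consecutive scales.}
On $\R^{m+1}$ consider the coefficient
\[
V(\xi,\vartheta)=\ell_n^H\Big(\si_n(\xi)+\sin(\vartheta/\ep_n)\,(\si_{n+1}-\si_n)(\xi),\ 0\Big).
\]
The last coordinate is constant along the flow, and $\|\nabla^kV\|_\infty\lesssim\ell_n^H\ep_n^{\ka-k}$ for $k\ge1$. Define $\la$ by $\la^{-3}=\ell_n^H\ep_n^{\ka-1}$. By the choice of $\beta$, it grows geometrically in $n$. For large $n$, Proposition \ref{prop:flow} applies with $M=2^{Ln}$, where $L$ is a large constant, to each of the fractional Brownian motions
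\[
r\longmapsto\ell_n^{-H}(B_{s+\ell_nr}-B_s),\qquad s\in\ell_{n+1}\N\cap[0,T].
\]
The exceptional probabilities are summable over $s$ and $n$. Hence almost surely, for large $n$, all such $s$, and all $t\in[s,s+\ell_n]$, $|u|\le1$, $|\xi|\le R_{n+1}$, we have
\begin{equation}\label{eq:onestep}
|\nabla\Psi^{n,u}_{st}(\xi)|\le\eta,\qquad|\Psi^{n+1,u}_{st}(\xi)-\Psi^{n,u}_{st}(\xi)|\le\ep_n .
\end{equation}
The first bound corresponds to $\vartheta=0$. The second is obtained by integrating the $\vartheta$-derivative over $[0,\pi\ep_n/2]$.

\smallskip\noindent\emph{Step 2: Proof of \eqref{eq:compare}.}
We argue by downward induction on $n$, the case $n=N$ being trivial. Split $[s,s+\ell_n]$ at its midpoint $r$. On either half, the induction hypothesis and \eqref{eq:onestep} bound $|\Psi^{N,u}-\Psi^{n,u}|$ by $E=(\Lambda2^{-\beta}+1)\ep_n$ on the ball of radius $R_{n+1}$. This settles the case $t\le r$.

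If $t>r$, let $\xi_1=\Phi^N_{sr}\xi$ and $\xi_2=\Phi^n_{sr}\xi$. The case $u=0$ gives $|\xi_1-\xi_2|\le E$. By \eqref{eq:coarse}, both points lie in the ball of radius $R_{n+1}$ when $n$ is large. The difference in \eqref{eq:compare} equals
\[
\big(\Psi^{N,u}_{sr}-\Psi^{n,u}_{sr}\big)(\xi)+\big(\Psi^{N,u}_{rt}-\Psi^{n,u}_{rt}\big)(\xi_1)+\big(\Psi^{n,u}_{rt}(\xi_1)-\Psi^{n,u}_{rt}(\xi_2)\big).
\]
Its norm is at most $(2+\eta)E\le\Lambda\ep_n$.
\end{proof}

\subsection{Existence of solutions}
We can now prove our main result.

\begin{theorem}\label{thm:exist}
Let $x=B$, let $m,d\ge1$ be arbitrary and assume Hypothesis \ref{hyp:holder}.

\noindent\emph{(i)} Almost surely, the following holds for every $a\in\R^m$. The paths $y^N=\Phi^N_{0\cdot}a$ are bounded in $\cac^\ga([0,T])$ for every $\ga<H$, and each of their uniform limit points is a uniform solution of \eqref{eq:main}.

\noindent\emph{(ii)} For every $a$, on an extension of the probability space, there is a process $y$ whose paths are such solutions and which is nonanticipating: for each $t$, $y|_{[0,t]}$ is conditionally independent of $B$ given $B|_{[0,t]}$.
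\end{theorem}

\begin{proof}
\emph{Step 1: H\"older bound.}
It suffices to consider $\ga$ as in \eqref{eq:coarse}. Since $2^nR_n^\ka=R_n$, we can choose $n$ so large that \eqref{eq:coarse} and \eqref{eq:compare} hold from level $n$ on, that $|a|\le R_n/2$, and that
\[
(2^nT+1)\big(\Lambda\ep_n+C(1+R_n)^\ka\ell_n^\ga\big)\le R_n/2 .
\]
Applying these two estimates successively on the dyadic intervals of length $\ell_n$, we get $\|y^N\|_\infty\le R_n$ for all $N\ge n$.

Let $[s,t]$ be a dyadic interval of length $\ell_k$, with $k\ge n$. If $N\ge k$, then \eqref{eq:coarse} and \eqref{eq:compare} at level $k$ give $|\der y^N_{st}|\lesssim\ep_k+\ell_k^\ga\lesssim\ell_k^\ga$. If $n\le N<k$, the same bound follows from \eqref{eq:coarse} at level $N$. Thus $\sup_N\|y^N\|_\ga<\infty$.

\smallskip\noindent\emph{Step 2: Identification of the limit.}
Set $Z^N_t(u)=\int_0^t\si_N(y^N_r)\,dB_{r+u}$, so that $Z^N_t(0)=y^N_t-a$. Fix $k\ge n$ and let $N\ge k$. Cut $[0,t]$ at the multiples of $\ell_k$. On each piece $[s,s']$, replace $\Psi^{N,u}_{ss'}(y^N_s)$ by $\Psi^{k,u}_{ss'}(y^N_s)$. By \eqref{eq:compare} the total error is at most $\Lambda(2^kT+1)\ep_k$. The new sum is H\"older continuous in $u$, uniformly in $N$ and $t$, by \eqref{eq:young} and \eqref{eq:shift}. So for $\ga'\in(\ga,H)$ and $|u|\le1$,
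\[
\sup_{t\le T}|Z^N_t(u)-Z^N_t(0)|\le2\Lambda(2^kT+1)\ep_k+C_k|u|^{\ga'-\ga}.
\]
We average over $u$ between $0$ and $h$, use \eqref{eq:average}, and let $y^N\to y$ along a subsequence. This yields
\[
\sup_{t\le T}|I^h_t(\si(y))-(y_t-a)|\le2\Lambda(2^kT+1)\ep_k+C_k|h|^{\ga'-\ga}.
\]
Let $h\to0$ and then $k\to\infty$. Since $\beta>1$, we obtain (i).

\smallskip\noindent\emph{Step 3: Proof of (ii).}
By (i) the laws of $(y^N,B)$ are tight. Let $(y,B)$ be a limit in law along a subsequence. The second marginal is fixed, so the convergence extends to bounded test functions which are continuous in $y$ and only measurable in $B$. One such function is $1\wedge\liminf_k\|y-y^k(B)\|_\infty$. By relative compactness it tends to zero along $y^N$. Hence $y$ is almost surely a limit point of $(y^k(B))_k$, and (i) applies to it. Another such function is $F(y|_{[0,t]})\big(G(B)-\be[G(B)\mid B|_{[0,t]}]\big)$, with $F,G$ bounded and continuous. Its expectation vanishes for $y^N$, hence for $y$. This is the conditional independence.
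\end{proof}

Proposition \ref{prop:riemann} applies to all these solutions. In (ii), Fubini's theorem then provides a deterministic sequence of partitions along which the Riemann sums converge uniformly, almost surely.

\section{The critical exponent}\label{sec:counter}

In this section $d=2$ and $\ka=1-H<1/2$. We first build a mechanism which records the winding of $B$ and turns it into a positive drift. After rescaling, a copy of amplitude $r$ has a $\ka$-H\"older norm and a drift which are both independent of $r$. Infinitely many copies will be run at once.

\subsection{A covering surface}
Let $\Gamma$ be the free product of three groups of order two, with generators $\tau_1,\tau_2,\tau_3$, and let $|g|$ be the length of the reduced word $g$. For $k\in\Z^2$ consider the slit
\[
\{k_1+\tfrac12\}\times[k_2-\tfrac18,k_2+\tfrac18],
\]
and label it by the $j\in\{1,2,3\}$ with $j\equiv k_2$ modulo $3$. Let $P$ be the set of endpoints of the slits. Take one copy of the slit plane for each $g\in\Gamma$. Glue these sheets so that crossing a slit with label $j$ leads from sheet $g$ to sheet $g\tau_j$. This defines a covering $\pi:\Sigma\to\R^2\setminus P$. We denote by $o$ the point above $0$ on the sheet of the empty word. Derivatives on $\Sigma$ are taken in the coordinate $\pi$, and $\R^3$ carries the maximum norm.

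\begin{lemma}\label{lem:F}
There is a smooth map $F=(G,Z):\Sigma\to\R^3\times\R_+$ with $F(o)=0$ such that:

\noindent\emph{(i)} $|G|\le4$, the derivatives $\nabla F$ and $\nabla^2F$ are bounded, and $Z\ge|g|-1$ on sheet $g$.

\noindent\emph{(ii)} The map $(\pi,G)$ is injective, and for all $p,q\in\Sigma$,
\[
|\nabla F(p)-\nabla F(q)|\lesssim\big(|\pi p-\pi q|+|G(p)-G(q)|\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: Construction.}
We encode words by decimals. Let $A=0$ on the empty word, and let $A(g\tau_j)=j+A(g)/10$ whenever $|g\tau_j|>|g|$. Then $A$ is injective, and $A(g)\in[j,j+\frac13]$ if $g$ ends with $\tau_j$. Surround each slit by the disc of radius $1/3$ with the same centre. Outside these discs we set $G=(A(g),0,0)$ and $Z=|g|$ on sheet $g$.

Consider one disc, with centre $\xi_0$, label $j$ and slit endpoints $\xi_\pm$, and identify $\R^2$ with $\mathbb C$. Above the disc, $\Sigma$ splits into double covers indexed by the pairs $(g,g\tau_j)$ with $|g\tau_j|>|g|$. Off the slit, let $\vartheta(\xi)\in(-\pi,\pi)$ be the argument of $(\xi-\xi_+)/(\xi-\xi_-)$. We choose three smooth functions with values in $[0,1]$, the same for all discs up to translation:
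\begin{itemize}
\item $\chi_0$ equals $1$ near the slit and vanishes for $|\xi-\xi_0|\ge1/5$;
\item $\chi_1$ equals $1$ for $|\xi-\xi_0|\le1/5$ and has compact support in the disc;
\item $\varrho$ equals $|\xi-\xi_\pm|^2$ near $\xi_\pm$, is positive elsewhere, and equals $1$ for $|\xi-\xi_0|\ge1/5$.
\end{itemize}
Put $\phi=\varrho e^{i\chi_0\vartheta/2}$ on sheet $g$ and $\phi=-\varrho e^{i\chi_0\vartheta/2}$ on sheet $g\tau_j$. Since $\vartheta$ jumps by $2\pi$ across the slit, $\phi$ is smooth on the double cover. It does not vanish, and it satisfies $|\nabla\phi|\lesssim|\phi|^{1/2}$ and $|\nabla^2\phi|\lesssim1$. With $\alpha=(1-\operatorname{Re}\phi)/2\in[0,1]$, we define
\[
G=\big((1-\alpha)A(g)+\alpha A(g\tau_j),\ \chi_1\phi\big)\in\R\times\mathbb C,\qquad Z=|g|+\alpha .
\]
This matches the definition outside the discs, and (i) holds.

\smallskip\noindent\emph{Step 2: Proof of (ii).}
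Suppose first that $p\ne q$ have the same projection $\xi$. Outside the discs, $\nabla F=0$ and $G(p)\ne G(q)$. Inside a disc we have $\phi(p)=\pm\phi(q)$, and there are three cases.
\begin{itemize}
\item If $\phi(p)=\phi(q)$, the points belong to pairs indexed by words $g\ne g'$. The first coordinates of $G$ differ by $(1-9\alpha/10)(A(g)-A(g'))\ne0$, while the gradients differ by $O(|A(g)-A(g')|)$.
\item If $\phi(p)=-\phi(q)$ and $|\xi-\xi_0|<1/5$, then $|G(p)-G(q)|\ge|\phi(p)|>0$, and both gradients are $O(|\phi(p)|^{1/2})$.
\item If $\phi(p)=-\phi(q)$ and $|\xi-\xi_0|\ge1/5$, exactly one of the two sheets has a word ending with $\tau_j$. Hence $|G(p)-G(q)|\ge2/3$.
\end{itemize}
In each case (ii) holds. For general $p,q$, join $\pi q$ to $\pi p$ by a path in $\R^2\setminus P$ of length at most $2|\pi p-\pi q|$, and lift it from $q$. By (i), $G$ and $\nabla F$ change by $O(|\pi p-\pi q|)$ along the lift. As $\nabla F$ is bounded, we are reduced to the previous situation.
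\end{proof}

We next extend $\nabla F$ to the ambient space. At the same time we build a map $E$ which recovers a small perturbation of $G$.

\begin{lemma}\label{lem:ext}
For each compact set $K\subset\Sigma$ there are $\rho\in(0,1)$ and maps $f:\R^2\times\R^3\to\R^{4\times2}$ and $E:\R^2\times\R^3\to\R^3$ such that:

\noindent\emph{(i)} $f(\pi p,G(p)+w)=\nabla F(p)$ and $E(\pi p,G(p)+w)=w$ for $p\in K$ and $|w|\le\rho$.

\noindent\emph{(ii)} $f(\xi,w)=0$ and $E(\xi,w)=(\rho,0,0)$ for $|w|\ge10$.

\noindent\emph{(iii)} With $C$ independent of $K$, we have $\|f\|_\infty+\|f\|_{1/2}\le C$ and
\[
|E(\xi,w)-E(\xi',w')|\le C|\xi-\xi'|+|w-w'| .
\]
\end{lemma}

\begin{proof}
The map $(\pi,G)$ is continuous and injective on $K$. So for small $\rho$, any $p,q\in K$ with $|\pi p-\pi q|+|G(p)-G(q)|\le4\rho$ lie in a common lift of a disc of $\R^2\setminus P$. For such points
\begin{equation}\label{eq:chart}
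|G(p)-G(q)|+|\nabla F(p)-\nabla F(q)|\le C|\pi p-\pi q| .
\end{equation}
Let $p,q\in K$ and $|w|,|w'|\le\rho$, and set $\Delta=|\pi p-\pi q|+|G(p)+w-G(q)-w'|$. If $\Delta\le2\rho$, then \eqref{eq:chart} applies. It shows that the prescriptions in (i) are consistent and obey (iii). If $\Delta>2\rho$, then $|w-w'|\le\Delta$ and $|\pi p-\pi q|+|G(p)-G(q)|\le2\Delta$, so (iii) follows from Lemma \ref{lem:F}. The sets appearing in (i) and (ii) are at distance at least $5$ in the second variable. Thus (iii) holds on their union. We extend each component by McShane's theorem, which preserves Lipschitz constants in any metric space, and we truncate $f$.
\end{proof}

\subsection{Growth of the winding}
Almost surely $B$ avoids $P$. Indeed, for $\ga\in(1/2,H)$, the probability that $B$ is within $Cn^{-\ga}$ of a given point $\xi\neq0$ at some time in $n^{-1}\N\cap[0,T]$ is $O(n^{1-2\ga})$. Hence $(B_t)_{t\ge0}$ has a lift $p(t)\in\Sigma$ with $p(0)=o$.

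\begin{lemma}\label{lem:growth}
There is $c_0>0$ such that $\bp(Z(p(L))\ge c_0L)\to1$ as $L\to\infty$.
\end{lemma}

\begin{proof}
\emph{Step 1: Extraction of independent variables.}
Choose $\vp_1,\vp_2,\vp_3\in C_c^\infty((0,1);\R^2)$ as follows. On $[\frac14,\frac34]$ we have $\vp_1=(1,0)$ and $\vp_2(t)=(t-\frac12,0)$. The function $\vp_3$ has zero first component, is supported in $(\frac14,\frac34)$, and equals $(0,1)$ on $[\frac38,\frac58]$. For $\ell>0$ and independent standard Gaussian variables $\zeta^i_k$, set
\[
Y_t=\sum_{k\ge0}\sum_{i=1}^3\zeta^i_k\,\vp_i(t/\ell-k).
\]
Let $\mu$ be a finitely supported vector measure on $\R_+$ with total mass zero. Then
\[
\be\langle\mu,B\rangle^2=c\int|\hat\mu(\omega)|^2|\omega|^{-1-2H}d\omega\ \gtrsim\ \|\mu\|^2_{W^{-2,2}}\ \gtrsim\ \be\langle\mu,Y\rangle^2 .
\]
The last step follows by duality from $\|\sum a^i_k\vp_i(\cdot/\ell-k)\|^2_{W^{2,2}}\lesssim\sum|a^i_k|^2$. Both processes vanish at time $0$, so the restriction on the mass is immaterial. For small $\eta>0$ we may therefore assume that $B=\tilde B+\eta Y$ on $\R_+$, where $\tilde B$ is a continuous Gaussian process independent of the $\zeta^i_k$.

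\smallskip\noindent\emph{Step 2: Good blocks.}
Call the block $[k\ell,(k+1)\ell]$ \emph{tame} if the oscillation of $\tilde B$ on it is at most $1/100$. We take first $\ell$ and then $\eta$ small. The ergodicity of the increments of $B$ and the law of large numbers for the $\zeta^i_k$ then show that, asymptotically, at least half of the blocks are tame.

Call a tame block \emph{good} if $|\eta\zeta^2_k-1|\le1/100$ and if, at its midpoint, $B^1$ is within $1/100$ of some $b\in\frac12+\Z$. Given $\tilde B$, tame blocks are good independently, with probability bounded below. So the number $N_L$ of good blocks in $[0,L]$ satisfies $\bp(N_L\ge c_1L)\to1$ for some $c_1>0$.

Let $\mathcal G$ be the $\si$-field generated by $\tilde B$ and all the $\zeta^1_k,\zeta^2_k$. It determines the good blocks. In a good block,
\[
|B^1_{(k+t)\ell}-b-(t-\tfrac12)|\le\tfrac3{100},\qquad t\in[\tfrac14,\tfrac34].
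\]
During this middle half the path thus goes from the left of the line $\{\xi_1=b\}$ to its right. It meets no other line carrying slits, and it meets this one only when $|t-\frac12|\le\frac3{100}$. At those times $B^2$ is within $1/100$ of its midpoint value. If that value is within $1/100$ of an integer congruent to $j$ modulo $3$, all these meetings occur inside a single slit with label $j$. The middle half then multiplies the word by $\tau_j$. Given $\mathcal G$, this event depends only on $\zeta^3_k$, and for each $j$ its probability is at least some constant $q>0$.

\smallskip\noindent\emph{Step 3: Conclusion.}
Let $g_L$ be the sheet of $p(L)$. Cut $[0,L]$ at the times $(k+\frac14)\ell$ and $(k+\frac34)\ell$. Given $\mathcal G$, this writes $g_L$ as a product of independent elements of $\Gamma$. Convolution by the law of any factor is a contraction of $\ell^2(\Gamma)$. The adjacency operator of the $3$-regular tree has norm $2\sqrt2$ \cite{Ke}. So for the middle half of a good block, the convolution has norm at most $\theta=1-(3-2\sqrt2)q<1$. It follows that $\bp(g_L=g\mid\mathcal G)\le\theta^{N_L}$ for every $g$. There are at most $3\cdot2^k$ words of length at most $k$, whence
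\[
\bp(|g_L|\le cL)\le\bp(N_L<c_1L)+3\cdot2^{cL}\theta^{c_1L}.
\]
This tends to zero for small $c$, and $Z(p(L))\ge|g_L|-1$.
\end{proof}

\subsection{A coefficient with no solution}
We now superpose rescaled copies of the mechanism.

\begin{theorem}\label{thm:nonexist}
Let $H\in(1/2,1)$, $d\ge2$ and $m\ge6$. There is a compactly supported coefficient $\si:\R^m\to\R^{m\times d}$, H\"older continuous of order $1-H$, with the following property. Almost surely, for every $T>0$, equation \eqref{eq:main} with $x=B$ and $a=0$ has no solution on $[0,T]$ in the sense of Definition \ref{def:sol}.
\end{theorem}

\begin{proof}
It suffices to treat $d=2$ and $m=6$. The assertion is local in time, so compact support can be obtained afterwards by a cutoff equal to $1$ near the origin.

\smallskip\noindent\emph{Step 1: Choice of the scales.}
We define $r_1=1>r_2>\cdots$ inductively. Given $r_n$, let $p_n(t)$ be the lift of $B_t/r_n^H$ starting from $o$. Choose a compact neighborhood $K_n$ of $o$ such that $p_n([0,1])\subset K_n$ with probability at least $1-2^{-n}$. Let $\rho_n,f_n,E_n$ be given by Lemma \ref{lem:ext} for $K_n$.

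The paths $\nabla F(p_i)$ are H\"older continuous of every order less than $H$. Since $\ka=1-H$, the chain rule for Young integrals gives
\begin{equation}\label{eq:chain}
r_iF(p_i(t))=\int_0^tr_i^\ka\,\nabla F(p_i(s))\,dB_s .
\end{equation}
We can thus choose a deterministic $h_n\in(0,2^{-n})$ such that, with probability at least $1-2^{-n}$,
\begin{equation}\label{eq:hn}
\sup_{t\le1}\Big|I^{h_n}_t\Big(\sum_{i\le n}r_i^\ka\nabla Z(p_i)\Big)-\sum_{i\le n}r_iZ(p_i(t))\Big|\le1 .
\end{equation}
Finally, we pick $r_{n+1}>0$ with $r_{n+1}\le\rho_nr_n/20$ and $r_{n+1}^\ka\le h_n$.

\smallskip\noindent\emph{Step 2: The coefficient.}
Write the points of $\R^6$ as $(\xi,w,z)\in\R^2\times\R^3\times\R$. Set $W_0(\xi,w)=w$ and
\[
W_n=r_nE_n\Big(\frac{\xi}{r_n^H},\frac{W_{n-1}}{r_n}\Big),\qquad S=\sum_{n\ge1}r_n^\ka f_n\Big(\frac{\xi}{r_n^H},\frac{W_{n-1}}{r_n}\Big),\qquad\si=\begin{pmatrix}\mathrm{Id}_2\\ S\end{pmatrix}.
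\]
By Lemma \ref{lem:ext}(iii), $W_n$ is $1$-Lipschitz in $w$ and $C\sum_ir_i^\ka$-Lipschitz in $\xi$. Between two points at distance $\Delta$, the function $S$ therefore varies by at most
\[
C\sum_nr_n^\ka\min\big(1,(\Delta/r_n)^{1/2}\big)\lesssim\Delta^\ka .
\]
Here we used $0<\ka<1/2$ and $r_{n+1}\le r_n/20$. So $\si$ is bounded and $\ka$-H\"older.

\smallskip\noindent\emph{Step 3: Every solution follows the lifts.}
By the Borel--Cantelli lemma, almost surely there is $T_0\in(0,1]$ such that $p_n([0,T_0])\subset K_n$ for all $n$. Let $y=(\xi,w,z)$ be a solution on $[0,T]$, where we may assume $T\le T_0$. Then $\xi=B$. Set
\[
e_n(t)=w_t-\sum_{i\le n}r_iG(p_i(t)).
\]
Suppose that $n\ge1$ and $|e_n(t)|\le20r_{n+1}$. Since $e_{i-1}=r_iG(p_i)+e_i$ and $|G|\le4$, a downward induction gives $|e_i(t)|\le\rho_ir_i$ for $1\le i\le n$. An upward induction based on Lemma \ref{lem:ext}(i) then shows that, for these $i$, we have $W_i(B_t,w_t)=e_i(t)$ and the $i$th term of $S(B_t,w_t)$ equals $r_i^\ka\nabla F(p_i(t))$.

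Suppose in addition that $|e_n(t)|\ge10r_{n+1}$. By Lemma \ref{lem:ext}(ii), the term of index $n+1$ vanishes and $|W_{n+1}|=\rho_{n+1}r_{n+1}\ge10r_{n+2}$. By induction, all later terms vanish too.

Hence $S(B_t,w_t)=\sum_{i\le n}r_i^\ka\nabla F(p_i(t))$ on any time interval where $10r_{n+1}\le|e_n|\le20r_{n+1}$. On such an interval the integral in Definition \ref{def:sol} is a Young integral, and \eqref{eq:chain} shows that $e_n$ is constant. As $e_n$ is continuous and $e_n(0)=0$, we conclude that $|e_n|\le10r_{n+1}$ on $[0,T]$. This holds for every $n$, so
\begin{equation}\label{eq:forced}
S(B_t,w_t)=\sum_{i\ge1}r_i^\ka\,\nabla F(p_i(t)),\qquad t\in[0,T].
\end{equation}

\smallskip\noindent\emph{Step 4: Divergence of the last coordinate.}
Almost surely \eqref{eq:hn} holds for all large $n$. The terms with $i>n$ in \eqref{eq:forced} have a sum bounded by $Cr_{n+1}^\ka\le Ch_n$. Their contribution to $I^{h_n}_t$ is therefore at most $C\sup_{s\le1}|B_{s+h_n}-B_s|$, which tends to zero. The last line of the equation thus forces
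\[
\sum_{i\ge1}r_iZ(p_i(t))\le z_t+1<\infty,\qquad t\in[0,T].
\]
On the other hand, $p_i(t)$ has the same law as $p(t/r_i)$ by self-similarity. For fixed $t>0$, Lemma \ref{lem:growth} gives $\bp(r_iZ(p_i(t))\ge c_0t)\to1$. So almost surely this inequality holds for infinitely many $i$. Since $Z\ge0$, the series diverges almost surely for every rational $t>0$, which is a contradiction.
\end{proof}

\begin{remark}
The coefficient of Theorem \ref{thm:nonexist} is also H\"older continuous of every order less than $1-H$. Theorems \ref{thm:exist} and \ref{thm:nonexist} therefore cover all $\ka\in(0,1)$. No adaptedness or H\"older regularity of $y$ was used in the proof of nonexistence.
\end{remark}

\begin{remark}
The obstruction is already visible with Young integrals. Keep only the first $n$ terms of $S$. The resulting coefficients converge uniformly and are bounded in $\cac^{1-H}$. The argument of Step 3 shows that each of them has exactly one solution on $[0,T_0]$, whose integral is a classical Young integral. Its last coordinate is $\sum_{i\le n}r_iZ(p_i(t))$, which tends to infinity with $n$ for every rational $t\in(0,T_0]$.
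\end{remark}

\end{document}
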